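\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}
\title[Neumann eigenvalue means on planar domains]{Sharp Neumann eigenvalue means on planar domains and triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the disk uniquely maximizes the geometric mean of the first
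two positive Neumann eigenvalues among all planar Lipschitz domains of
given area, as conjectured by Polterovich. Dai and Sun recently solved
this problem in the class of triangles, together with the perimeter
problem for the harmonic mean. We strengthen both of their inequalities
to larger power means, and show that their perimeter bound fails for a
rhombus. The proof for general domains twists the phase of the disk
eigenfunctions and transplants them to an ellipse determined by the
eigenvalue ratio. All the inequalities come with stability bounds.
\end{abstract}
\maketitle

\section{Introduction}

The Neumann eigenvalues of a planar region are the squared frequencies
of a freely vibrating membrane of that shape. Throughout, a domain
$\Omega\subset\R^2$ is a bounded connected open set with Lipschitz
boundary, of area $A$ and perimeter $L$. Its eigenvalues, repeated
according to multiplicity, are
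\[
 0=\mu_1(\Omega)<\mu_2(\Omega)\leq\mu_3(\Omega)\leq\cdots.
\]
The quantities $\mu_jA$ and $\mu_jL^2$ depend only on the shape. On the
unit disk, $\mu_2=\mu_3=\mu_*$, where $\sqrt{\mu_*}=1.84118\ldots$ is the
first positive zero of the Bessel derivative $J_1'$. We compare the
two lowest positive eigenvalues through the power means
\[
 M_p(x,y)=\left(\frac{x^p+y^p}{2}\right)^{1/p},\qquad
 H=M_{-1},\qquad G(x,y)=M_0(x,y)=\sqrt{xy}.
\]
These increase with $p$, so a bound for a larger exponent is a stronger
statement. Arguments are omitted when they are $(\mu_2,\mu_3)$.

Szeg\H{o} and Weinberger proved that $\mu_2A\leq\pi\mu_*$, with equality
only for disks \cite{Szego,Weinberger}. Szeg\H{o}'s argument gives
$HA\leq\pi\mu_*$ on simply connected domains, and He, Li and Tang have
removed the topological hypothesis \cite{HLT}. For triangles, Laugesen
and Siudeja showed that the equilateral shape maximizes $\mu_2L^2$ and
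$HA$ \cite{LS}. Dai and Sun \cite[Theorem~1.1]{DS} then proved their two
conjectures
\begin{equation}\label{eq:DS}
 HL^2\leq16\pi^2,\qquad GA\leq\frac{4\pi^2}{3\sqrt3}
 \qquad\text{for triangles},
\end{equation}
and pointed to wider classes of domains as a problem beyond their method.

For the geometric mean, the natural extension is that the disk is optimal
when no restriction is placed on the shape. A 2009 seminar abstract of
Enache attributes this conjecture to Polterovich and announces a proof
for simply connected domains \cite{Enache}. We know of no published proof
of that announcement; related product estimates appear in \cite{EP}.
The best general information we know consists of the inequality of Bucur
and Henrot \cite{BH},
\begin{equation}\label{eq:BH}
 \mu_3A\leq2\pi\mu_*,
\end{equation}
and a constraint of Li and Wang \cite[Proposition~1.10]{LW}, which for
$A=\pi$ can be written
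\begin{equation}\label{eq:LW}
 \frac1{\mu_2+1}+\frac1{\mu_3+1}\geq\frac2{\mu_*+1}.
\end{equation}
Together they still allow $\mu_2\mu_3$ to exceed the disk value by
$21$ percent.

Our main result settles the problem for all domains, convex or not, and
of any connectivity.

\begin{theorem}\label{thm:main}
For every planar domain $\Omega$,
\[
 G(\mu_2,\mu_3)A\leq\pi\mu_*.
\]
Equality holds precisely for disks.
\end{theorem}

The constant for triangles is smaller, so \eqref{eq:DS} is not a
consequence of this theorem. Our second result shows that both
inequalities in \eqref{eq:DS} hold for larger means.

\begin{theorem}\label{thm:triangle}
For every nondegenerate triangle,
\[
 M_{-99/100}(\mu_2,\mu_3)L^2\leq16\pi^2,\qquad
 M_{1/30}(\mu_2,\mu_3)A\leq\frac{4\pi^2}{3\sqrt3}.
\]
In each case equality holds precisely for equilateral triangles. The
inequality $HL^2\leq16\pi^2$ does not extend to convex quadrilaterals:
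it fails for the rhombus with angle $\pi/3$.
\end{theorem}

The proofs also bound the deficits. For a domain, define the relative
frequency gap
\[
 \lambda=\frac{\sqrt{\mu_3}-\sqrt{\mu_2}}{\sqrt{\mu_3}+\sqrt{\mu_2}},
\]
and let $\mathcal F$ be the Fraenkel asymmetry, the infimum of
$|\Omega\mathbin\triangle B|/A$ over disks $B$ of area $A$. For a triangle
with sides $\ell_i$, put $\mathcal A=L^{-2}\sum_{i<j}(\ell_i-\ell_j)^2$.

\begin{corollary}\label{cor:stability}
There is an absolute constant $c_*>0$ such that every planar domain satisfies
\[
 1-\frac{GA}{\pi\mu_*}\geq\max\left\{\frac{\lambda^2}{40},\,c_*\mathcal F^2\right\}.
\]
Every nondegenerate triangle satisfies
\[
 1-\frac{HL^2}{16\pi^2}\geq\frac2{131}\mathcal A,\qquad
 1-\frac{27\mu_2\mu_3A^2}{16\pi^4}\geq\frac2{21}\mathcal A.
\]
\end{corollary}

The corresponding constants in \cite[Corollary~1.2]{DS} are $1/4800$ and
$2/1251$.

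Theorem~\ref{thm:main} presents two difficulties. The curve bounding
\eqref{eq:LW} is tangent to $\mu_2\mu_3=\mu_*^2$ at the disk and lies on
the wrong side of it. Weinberger's radial functions, which give
\eqref{eq:LW}, must therefore be improved at second order in $\lambda$.
On the other hand, his passage from an arbitrary domain to the disk
requires the disk to be a superlevel set of a certain density. A generic
correction of the trial functions destroys this property at first order.

We keep Weinberger's scheme, but compare $\Omega$ with an ellipse whose
axes are fixed by the ratio $\mu_3/\mu_2$. The complex disk eigenfunction
is multiplied by $e^{-i\lambda xy}$ before it is transplanted. This one
factor supplies the second-order gain. It also makes the boundary phase
nearly proportional to arclength, so that the ellipse is a superlevel set
up to an error of order $\lambda^4$ in the integral. Phases proportional
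to arclength go back to the Steklov product inequality of Hersch, Payne
and Schiffer \cite{HPS}. Securing orthogonality to the first
nonconstant eigenfunction by a degree argument follows the idea of
\cite{GNP,BH}.

Theorem~\ref{thm:triangle} is more modest and is not independent of
\cite{DS}. Near the equilateral shape we use the trial space and the
coefficient enclosures of that paper, quoted in Lemma~\ref{lem:DS}. The
additional ingredient is a pair of tangential vector fields taken from the
right isosceles triangle. It combines the transplantation method of
\cite{LS} with the vector field viewpoint of Rohleder \cite{Rohleder} and
one-dimensional estimates in the manner of Hersch \cite{Hersch}.

Several questions remain open. The exponents in
Theorem~\ref{thm:triangle} and the constants in
Corollary~\ref{cor:stability} are not claimed to be optimal. The regular
$N$-gon maximizes $\mu_2A$ among $N$-gons, by Endo and Osting for convex
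quadrilaterals \cite{EO} and by Luo and Xie in general \cite{LX}. We do not
prove the same for $GA$ when $N\geq4$, although their expansion for
regular polygons shows that Theorem~\ref{thm:main} is sharp for $N$-gons up
to a factor $1+O(N^{-3})$. Nor do we treat the product of $d$ eigenvalues in
dimension $d\geq3$.

Section~\ref{sec:variational} fixes the position and scale of the domain.
Sections~\ref{sec:pair} and~\ref{sec:geometric} construct and estimate the
elliptic trial pair. Triangles are treated in Sections~\ref{sec:fields}
and~\ref{sec:triangles}, and Section~\ref{sec:completion} completes the
proofs. The scalar integrals are evaluated in Appendix~\ref{app:integrals}.

\section{Variational comparison and normalization}\label{sec:variational}

Let $\varphi$ be an eigenfunction for $\mu_2$. A function
$f\in H^1(\Omega)$ of mean zero satisfies
$\int|\nabla f|^2\geq\mu_2\int f^2$. If it is also orthogonal to
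$\varphi$, then $\mu_2$ may be replaced by $\mu_3$. A pair of trial
functions thus needs three orthogonality conditions, and the rigid motions
of the plane have three parameters.

\begin{lemma}[Choice of position]\label{lem:position}
Let $F=(f_1,f_2):\R^2\to\R^2$ be bounded, Lipschitz and odd, and suppose
that $F(P)\cdot P\to+\infty$ as $|P|\to\infty$. After a rigid motion of
$\Omega$,
\[
 \int_\Omega|\nabla f_1|^2\geq\mu_2\int_\Omega f_1^2,\qquad
 \int_\Omega|\nabla f_2|^2\geq\mu_3\int_\Omega f_2^2.
\]
\end{lemma}
\begin{proof}
Let $R_\tau$ be rotation through the angle $\tau\in[0,\pi]$. For
$p\in\R^2$, set
\[
 C_\tau(p)=\int_\Omega R_\tau F\bigl(R_{-\tau}(P+p)\bigr)\dd P,\qquad
 h_\tau(p)=\int_\Omega f_2\bigl(R_{-\tau}(P+p)\bigr)\varphi(P)\dd P.
\]
It suffices to find a common zero of these continuous functions. The
growth hypothesis gives an open disk $B$ centered at the origin such that
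$C_\tau(p)\cdot p>0$ for all $p\in\partial B$ and all $\tau$. Hence
$\deg(C_\tau,B,0)=1$.

Suppose there is no common zero, and put
$U_\tau^\pm=\{p\in B:\pm h_\tau(p)>0\}$. The union of the sets
$U_\tau^+\times\{\tau\}$ is open in $\R^2\times[0,\pi]$, and $C$ does not
vanish on its relative boundary. The same is true of $U_\tau^-$. By
homotopy invariance on varying open sets \cite{Lloyd}, the integers
$d^\pm=\deg(C_\tau,U^\pm_\tau,0)$ do not depend on $\tau$. Additivity gives
$d^++d^-=1$. Since $F$ is odd, $C_\pi=C_0$ and $h_\pi=-h_0$. Thus
$U_\pi^+=U_0^-$ and $d^+=d^-$, a contradiction.
\end{proof}

Write $t=\lambda^2$ and $\kappa=GA/(\pi\mu_*)$. We dilate $\Omega$ so that
$A=\pi(1-t)$. Since $\sqrt{\mu_3/\mu_2}=(1+\lambda)/(1-\lambda)$, this gives
\begin{equation}\label{eq:scale}
 \mu_2=\kappa\omega_1,\qquad \mu_3=\kappa\omega_2,\qquad
 \omega_1=\frac{\mu_*}{(1+\lambda)^2},\qquad
 \omega_2=\frac{\mu_*}{(1-\lambda)^2}.
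\end{equation}
Large gaps will be handled by \eqref{eq:BH}. In the next two sections we
assume $0<t\leq1/8$.

\section{The elliptic trial pair}\label{sec:pair}

Let $(x,y)=(\rho\cos\theta,\rho\sin\theta)$ range over the unit disk, and
let $E$ be its image under
\[
 (X,Y)=\bigl((1+\lambda)x,(1-\lambda)y\bigr).
\]
Then $|E|=A$. The profile
$g(\rho)=J_1(\sqrt{\mu_*}\rho)/J_1(\sqrt{\mu_*})$ increases from $0$ to
$1$, and $U=g(\rho)e^{i\theta}$ is a smooth Neumann eigenfunction of the
disk with eigenvalue $\mu_*$. On $\overline E$ define
\begin{equation}\label{eq:F}
 F=f_1+if_2=Ue^{-i\lambda xy}=g(\rho)e^{i\phi},\qquad
 \phi=\theta-\frac\lambda2\rho^2\sin2\theta.
\end{equation}
Extend $F$ to the plane by $F(P)=F(\Pi P)$, where $\Pi$ is the
nearest-point projection onto $\overline E$. The extension is odd and
Lipschitz, and $|F|\leq1$.

On $\partial E$, the phase $\phi$ increases with $\theta$ and fixes the
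multiples of $\pi/2$. Thus $F$ and the outer normal $n$ lie in the same
open quadrant or on the same half-axis, and $F\cdot n>0$. Outside $E$ we
have $P=\Pi P+\operatorname{dist}(P,E)\,n$, so $F(P)\cdot P\to+\infty$.
Lemma~\ref{lem:position} therefore applies to $F$.

Put $\alpha_i=1/(\omega_i+1)$, so that $\alpha_1>\alpha_2$. With
gradients taken in $(X,Y)$, introduce the density
\begin{equation}\label{eq:w}
 w=\sum_{i=1}^2\alpha_i\bigl(|\nabla f_i|^2-\omega_if_i^2\bigr)
  =\sum_{i=1}^2\alpha_i\bigl(|\nabla f_i|^2+f_i^2\bigr)-|F|^2.
\end{equation}
The weights are chosen so that $w$ is constant wherever
$|F|\equiv1$ and $|\nabla\phi|=1$.

\begin{lemma}[Reduction to the ellipse]\label{lem:reduction}
Every measurable set $\Omega$ with $|\Omega|=|E|$ satisfies
\[
 \frac1{|E|}\int_\Omega w\leq\frac1{|E|}\int_Ew+\frac59\alpha_1t^2.
\]
\end{lemma}
\begin{proof}
The curve $\rho=\text{constant}$ has arclength element
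$\rho(1+t-2\lambda\cos2\theta)^{1/2}\dd\theta$. The derivative of $\phi$
with respect to this arclength is
\[
 k(\rho,\theta)=\frac{1-\lambda\rho^2\cos2\theta}
 {\rho\,(1+t-2\lambda\cos2\theta)^{1/2}}.
\]
On the boundary,
\[
 k(1,\theta)^2=1-\varepsilon(\theta),\qquad
 \varepsilon(\theta)=\frac{t\sin^22\theta}{1+t-2\lambda\cos2\theta}.
\]
The denominator equals $\sin^22\theta+(\lambda-\cos2\theta)^2$, so
$0\leq\varepsilon\leq t$. The Poisson integral formula shows that
$\varepsilon$ has mean $t/2$. Hence the mean of $\varepsilon^2$ is at most
$t^2/2$.

Set $c=1-\alpha_1-\alpha_2$, which is positive because
$\omega_1\omega_2>1$, and $S=\alpha_1\sin^2\phi+\alpha_2\cos^2\phi$.
Outside $E$ we have $F=e^{i\phi}$. Since $\Pi$ is $1$-Lipschitz and
$k(1,\theta)\leq1$, we also have $|\nabla\phi|\leq1$ there. Consequently
\begin{equation}\label{eq:outside}
 w+c=(|\nabla\phi|^2-1)S\leq0\qquad\text{outside }E.
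\end{equation}
Inside $E$, retain only the derivatives along the curves
$\rho=\text{constant}$. This gives $w\geq g^2[(k^2-1)S-c]$. As $g^2\leq1$
and $0<S\leq\alpha_1$,
\begin{equation}\label{eq:inside}
 w+c\geq-\alpha_1(1-k^2)_+\qquad\text{in }E.
\end{equation}

To estimate the last term, let $\beta=-\lambda\cos2\theta$. We claim that
$1+\beta\rho^2\geq(1+\beta)\rho^{11/20}$. This is clear for $\beta\leq0$.
For $\beta>0$ it follows from the weighted arithmetic--geometric mean
inequality, since $2\beta/(1+\beta)<11/20$ when $\beta^2\leq1/8$. Therefore
$k^2\geq(1-\varepsilon)\rho^{-9/10}$, and
\[
 \int_0^1(1-k^2)_+\,\rho\dd\rho
 \leq\int_0^1\bigl(\rho^{9/10}-1+\varepsilon\bigr)_+\,\rho^{-1/10}\dd\rho
 =\frac59\varepsilon^2.
\]
Integrating in $\theta$ gives $|E|^{-1}\int_E(1-k^2)_+\leq\frac59t^2$.
Finally, \eqref{eq:outside} and \eqref{eq:inside} yield
\[
 \int_\Omega(w+c)\leq\int_E(w+c)_+
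 \leq\int_E(w+c)+\alpha_1\int_E(1-k^2)_+.
\]
The constant $c$ cancels because the areas agree.
\end{proof}

\section{The geometric mean}\label{sec:geometric}

It remains to integrate $w$ over the ellipse. In this section we write
$\mu=\mu_*$, $\sigma=(1-t)^2$, and $\av{h}=\int_Eh\big/\int_Eg^2$. Put
$g_\pm=g/\rho\pm g'$. Appendix~\ref{app:integrals} gives
\begin{equation}\label{eq:moments}
\begin{gathered}
 \frac1{|E|}\int_Eg^2=1-\frac1\mu,\qquad
 m_2:=\av{\rho^2g^2}=\frac{\mu+1}{3(\mu-1)},\qquad
 m_4:=\av{\rho^4g^2}=\frac{\mu+4}{5\mu},\\
 \av{g_+^2}=3\mu m_2,\qquad
 n_4:=\av{\rho^4g_+^2}=\frac{\mu+4}5-\frac{2(\mu-2)}{3(\mu-1)}.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:geometric}
If $0<t\leq1/8$ and $|\Omega|=|E|$, then
$|E|^{-1}\int_\Omega w\leq-t/40$.
\end{proposition}
\begin{proof}
By \eqref{eq:w},
\begin{equation}\label{eq:PQ}
 \av w=\frac{\alpha_1+\alpha_2}2\mathcal P+\frac{\alpha_1-\alpha_2}2\mathcal Q-1,
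\end{equation}
where $\mathcal P=\av{|F_X|^2+|F_Y|^2+|F|^2}$ and
$\mathcal Q=\operatorname{Re}\av{F_X^2+F_Y^2+F^2}$.

\smallskip\noindent\emph{The sum $\mathcal P$.}
We have $\phi_x=-y(\rho^{-2}+\lambda)$ and $\phi_y=x(\rho^{-2}-\lambda)$.
Since $\av{|U_x|^2}=\av{|U_y|^2}=\mu/2$, it follows that
\[
 \av{|F_x|^2}=\frac{\mu+tm_2}2+\lambda,\qquad
 \av{|F_y|^2}=\frac{\mu+tm_2}2-\lambda.
\]
Divide these by $(1+\lambda)^2$ and $(1-\lambda)^2$, respectively. With
$B=\mu(1+t)$, the result is
\begin{equation}\label{eq:P}
 \sigma\mathcal P=B+\sigma+t\bigl((1+t)m_2-4\bigr).
\end{equation}

\smallskip\noindent\emph{The difference $\mathcal Q$.}
Let $V=e^{-i\lambda xy}$, and abbreviate $J_j=J_j(\lambda\rho^2)$. By
Bessel's integral, the angular mean of $V^2e^{2ij\theta}$ is $J_j$. In
particular, $\av{F^2}=\av{g^2J_1}$. Next,
\[
 F_x^2+F_y^2=U_x(UV^2)_x+U_y(UV^2)_y+U^2(V_x^2+V_y^2),
\]
and $V_x^2+V_y^2=-t\rho^2V^2$. The weak eigenvalue equation for $U$ gives
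\[
 \av{F_x^2+F_y^2}=\av{(\mu-t\rho^2)g^2J_1}.
\]
Differentiating \eqref{eq:F} in polar coordinates, we also find
\[
 F_x-iF_y=V\bigl(g_+-\lambda\rho ge^{2i\theta}\bigr),\qquad
 F_x+iF_y=V\bigl(\lambda\rho g-g_-e^{2i\theta}\bigr).
\]
Add the squares and average. Using $g_++g_-=2g/\rho$ and
$\lambda\rho^2(J_0+J_2)=2J_1$, we obtain
\[
 2\av{F_x^2-F_y^2}=\av{g_+^2J_0+g_-^2J_2}-2\lambda\av{g^2J_1}.
\]
Now $\sigma(F_X^2+F_Y^2)=(1+t)(F_x^2+F_y^2)-2\lambda(F_x^2-F_y^2)$, so
\[
 \sigma\mathcal Q=-\lambda\av{g_+^2J_0+g_-^2J_2}
 +\av{\bigl[(1+t)(\mu-t\rho^2)+1+t^2\bigr]g^2J_1}.
\]
The square bracket is positive. Moreover, $J_0\geq1-t\rho^4/4$,
$J_1\leq\lambda\rho^2/2$, and $J_2\geq0$. Hence
\begin{equation}\label{eq:Q}
 \sigma\mathcal Q\leq\lambda\left[-3\mu m_2+\frac t4n_4
 +\frac{m_2}2(B+1+t^2)-\frac{t(1+t)}2m_4\right].
\end{equation}

\smallskip\noindent\emph{The resulting polynomial.}
Set $N=\sigma(\omega_1+1)(\omega_2+1)=\mu^2+2B+\sigma$. Then
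\[
 N\frac{\alpha_1+\alpha_2}2=B+\sigma,\qquad
 N\frac{\alpha_1-\alpha_2}2=2\lambda\mu,\qquad
 (B+\sigma)^2-\sigma N=4t\mu^2.
\]
Substituting \eqref{eq:P} and \eqref{eq:Q} in \eqref{eq:PQ} gives
\begin{equation}\label{eq:cubic}
 \sigma N\av w\leq t\,(c_0+c_1t+c_2t^2+m_2t^3),
\end{equation}
where
\begin{align*}
 c_0&=4(\mu^2-\mu-1)-m_2(5\mu^2-2\mu-1),\\
 c_1&=m_2(\mu^2+2\mu-1)-4(\mu-2)+\tfrac12\mu n_4-\mu m_4,\\
 c_2&=m_2(2\mu-1)-4-\mu m_4.
\end{align*}
By Appendix~\ref{app:integrals}, $c_0<-2$, $c_1<5.4$, and $c_2+m_2<0$.
The right side of \eqref{eq:cubic} is therefore at most $t(-2+5.4t)$,
which is negative.

For the error in Lemma~\ref{lem:reduction}, the bound
$(1-\lambda)(1+\lambda)^2\leq32/27$ gives
\[
 \sigma N\alpha_1=\sigma\bigl(\mu(1+\lambda)^2+\sigma\bigr)
 \leq\mu\,(32/27)^2+1<5.77.
\]
Since $1-1/\mu>0.705$ and $t\leq1/8$, we conclude that
\[
 \frac{\sigma N}{|E|}\int_\Omega w\leq0.705\,t(-2+5.4t)+3.21t^2\leq-0.53t.
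\]
Finally, $\sigma(1+t)\leq1$ implies $\sigma N\leq(\mu+1)^2<19.3$, and
$0.53/19.3>1/40$.
\end{proof}

\section{Tangential trial fields on triangles}\label{sec:fields}

We turn to triangles and use the coordinates of \cite{DS}. Let $T$ have
vertices $(\pm1,0)$ and $(a,b)$, with $a\geq0$ and $b>0$, the base being
a longest side. Write the other sides as $r\pm s$. Then
\[
 1<r\leq2,\quad 0\leq s\leq2-r,\quad a=rs\leq1,\quad
 q:=a^2+b^2=r^2+s^2-1,\quad L=2(r+1).
\]
The following estimate is exact for the right isosceles triangle. It
stays effective as $b\to0$.

\begin{lemma}[A tangential pair]\label{lem:fields}
Put $\chi=\min\{1,\sqrt q\}$ and
\[
 \gamma=\frac32-\frac8{\pi^2},\qquad
 k_1=\frac{\pi^2}{48}+\frac14-\frac2{\pi^2},\qquad
 k_2=\frac{\pi^2}{12}-\frac18.
\]
Then
\[
 \pi^2\left(\frac1{\mu_2}+\frac1{\mu_3}\right)
 \geq3+\gamma(q-1)-\frac{k_1(q-1)^2+k_2a^2}{1+\chi}.
\]
\end{lemma}
\begin{proof}
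Identify $T$ with $D=\{(\xi,\zeta):\zeta>0,\ |\xi|+\zeta<1\}$ through
$(X,Y)=(\xi+a\zeta,b\zeta)$. All integrals are taken with respect to
$\dd\xi\dd\zeta$, which has total mass one. The functions
\[
 v_1=2\sin\frac{\pi\xi}2\cos\frac{\pi\zeta}2,\qquad
 v_2=\cos\pi\xi-\cos\pi\zeta
\]
are orthonormal Neumann eigenfunctions of $D$, with eigenvalues
$\nu_1=\pi^2/2$ and $\nu_2=\pi^2$. Define vector fields on $T$ by
\[
 Z_i=\nu_i^{-1}\bigl(\partial_\xi v_i+a\,\partial_\zeta v_i,\;
 b\,\partial_\zeta v_i\bigr).
\]
The chain rule gives $\int Z_i\cdot\nabla\psi=\int v_i\psi$ for
$\psi\in H^1(T)$. Parity in $\xi$ and Appendix~\ref{app:integrals} give
\begin{equation}\label{eq:Zmass}
 \pi^2\int\bigl(|Z_1|^2+|Z_2|^2\bigr)=3+\gamma(q-1).
\end{equation}

Decompose $Z_i$ according to the orthogonal Helmholtz splitting
$L^2(T;\R^2)=\nabla H^1(T)\oplus\nabla^\perp H_0^1(T)$. If $\varphi_j$ are
orthonormal eigenfunctions of $T$, the gradient part of $Z_i$ has squared
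norm $\sum_{j\geq2}(\int v_i\varphi_j)^2/\mu_j$. The numbers
$\sum_i(\int v_i\varphi_j)^2$ lie in $[0,1]$ and have sum two. The
two gradient parts therefore contribute at most $1/\mu_2+1/\mu_3$.

The other part of $Z_i$ has squared norm
\begin{equation}\label{eq:solenoidal}
 \sup_{0\ne\psi\in H_0^1(T)}
 \frac{(\int\psi\,b\curl Z_i)^2}{\int b^2|\nabla\psi|^2}.
\end{equation}
Since $\partial_X=\partial_\xi$ and $b\,\partial_Y=\partial_\zeta-a\partial_\xi$,
we have $b\curl Z_1=(1-q)e_1$ and $b\curl Z_2=-ae_2$, where
\[
 e_1=\cos\frac{\pi\xi}2\sin\frac{\pi\zeta}2,\qquad
 e_2=\cos\pi\xi+\cos\pi\zeta.
\]
Also $a\leq\chi$ and $\chi^2\leq q$, so the denominator dominates a convex
combination of two directional energies:
\[
 b^2|\nabla\psi|^2=q\psi_\xi^2-2a\psi_\xi\psi_\zeta+\psi_\zeta^2
 \geq\sum_\pm\frac{1\pm a/\chi}2(\psi_\zeta\mp\chi\psi_\xi)^2.
\]
The chord of $D$ through $(\xi,\zeta)$ in the direction $(\mp\chi,1)$
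starts on the base. It ends at a height $\ell$ with
$\ell-\zeta\leq(1-\zeta\pm\xi)/(1+\chi)$. On this chord apply the inequality
\[
 \int_0^\ell\psi'^2\dd\zeta\geq\int_0^\ell\frac{2\psi^2}{\zeta(\ell-\zeta)}\dd\zeta,
\]
which follows from the ground state $\zeta(\ell-\zeta)$. Cauchy--Schwarz
and the evenness of $e_i$ in $\xi$ then give
\[
 \left(\int e_i\psi\right)^2
 \leq\frac{\int e_i^2\,\zeta(1-\zeta)}{2(1+\chi)}
 \int(\psi_\zeta\mp\chi\psi_\xi)^2
 =\frac{k_i}{\pi^2(1+\chi)}\int(\psi_\zeta\mp\chi\psi_\xi)^2
\]
for either sign; the value of the integral is computed in
Appendix~\ref{app:integrals}. This bounds \eqref{eq:solenoidal}.
Subtracting the two bounds from \eqref{eq:Zmass} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:cap}
If $r\leq1.46$, then $16\pi^2/(HL^2)>1+1/130$.
\end{lemma}
\begin{proof}
We use $0.6894<\gamma<0.6895$, $k_1<0.253$, and $k_2<0.6975$. The function
\[
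 \Gamma(r)=3-\frac{(r+1)^2}2+\gamma(r^2-2)
\]
decreases on $[1,2]$. By Lemma~\ref{lem:fields}, it is enough to show that
\[
 \Psi:=\Gamma(r)-\left(\frac{k_2r^2}{1+\chi}-\gamma\right)s^2
 -\frac{k_1(q-1)^2}{1+\chi}>0.0233,
\]
because $0.0233>(r+1)^2/260$.

If $q\leq1$, then $r^2\leq1+\chi$ and $0\leq1-q\leq2-r^2$. Thus
$\Psi\geq\Gamma(r)-0.253(2-r^2)^2-0.009$. The right side is concave on
$[1,\sqrt2]$ and exceeds $0.048$ at both endpoints.

If $q\geq1$, then $\chi=1$ and $q-1\leq2(r-1)^2$. The last term subtracted
in $\Psi$ is at most $0.506\cdot0.46^4<0.0227$. The middle term is at
most $0.009$ for $r\leq\sqrt2$. For $r\geq\sqrt2$ it is at most
$0.054(2-\sqrt2)^2<0.0186$. Since $\Gamma(1.46)>0.0649$, we obtain
$\Psi>0.0236$.
\end{proof}

\section{The two means on triangles}\label{sec:triangles}

The remaining shapes are described by the anisotropy $\eta\in[0,1)$, where
\[
 u=\eta^2=1-\frac{48A^2}{\Sigma^2},\qquad \Sigma=\ell_1^2+\ell_2^2+\ell_3^2.
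\]
We recall some elementary geometry from \cite[Sections~4 and~5]{DS}.
Pulled back to an equilateral triangle, the energy of $T$ has a constant
coefficient matrix with eigenvalues in the ratio $(1+\eta):(1-\eta)$. The
squared sides are $\frac13\Sigma(1-\eta\cos(\vartheta+2\pi j/3))$,
$j=0,1,2$, for some angle $\vartheta$. Furthermore,
\begin{equation}\label{eq:eta}
 u\geq2\mathcal A,\qquad \eta\leq\frac{2\left(1-(r-1)^2\right)}{2+(r-1)^2}.
\end{equation}
The shape is determined by $u$ and a second invariant $v$, with
$|v|\leq\eta^3$. The next lemma collects the spectral facts that we take
from \cite{DS}.

\begin{lemma}[Dai--Sun]\label{lem:DS}
Let $0<\eta<1$ and $e=2\pi^2/3$. There are functions
$\mathcal J,\mathcal D,F_G,\mathcal Y,\mathcal W$ of $(u,v)$, and
polynomials $p_G,p_H$, with the following properties.
\begin{enumerate}
\item For $|v|\leq\eta^3$,
\[
 0<\mathcal J\leq1-0.726u+0.043u^2+0.095\eta^3,\qquad
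 0<\mathcal{DJ}\leq e^2\mathcal J^2(1-0.59u).
\]
\item We have $16\pi^4/(27\mu_2\mu_3A^2)\geq1+e^2F_G/(\mathcal{DJ})$, and
$F_G\geq u\,p_G(\eta)$ when $u\leq9/10$. The polynomial $p_G$ decreases
on $[0,1]$.
\item We have $16\pi^2/(HL^2)\geq\mathcal Y/\mathcal W$ and
$0<\mathcal W\leq9-u$. The difference $\mathcal Y-\mathcal W$ increases
with $v$, and at $v=-\eta^3$ one has
$\mathcal Y=9-u+u\,p_H(\eta)/(\mathcal{DJ})$. The polynomial $p_H$ exceeds
$4.43$ on $[0,0.4]$ and decreases on $[0.4,0.775]$.
\item If the longest side has length $2$, then $\mu_2\mu_3<90$.
\end{enumerate}
In increasing degree, and with errors below $10^{-6}$, the coefficients are
\[
\begin{array}{lrrrrrr}
p_G:&.244100&-.221099&-.401992&.325011&.195693&-.107516\\
    &-.038765&.004181&-.000010\\[2pt]
p_H:&11.360043&6.718733&-35.527940&-18.530405&35.266653&13.807750\\
    &-13.711071&-1.881133&2.377526&-.314987&-.102749
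\end{array}
\]
\end{lemma}

In \cite{DS}, the objects $\mathcal J,\mathcal D,\mathcal Y,\mathcal W,p_G$
are called $J_0,D_0,Y,W,p$. Part~(1) follows from Table~2 there and from the
identity and bound $D_0J_0=J_0^2\det\widehat S$,
$\det\widehat S\leq e^2-(81/16)^2u$ of Section~5. Parts~(2) and~(3) are
contained in Sections~4--6, in particular in the proofs of
Propositions~5.1 and~6.1. Part~(4) is their inequality~(3.1).

\begin{proposition}\label{prop:triangle}
Every nondegenerate triangle satisfies
\[
 \frac{16\pi^2}{HL^2}\geq1+\frac u{130},\qquad
 \frac{16\pi^4}{27\mu_2\mu_3A^2}\geq1+\frac u{20}.
\]
\end{proposition}
\begin{proof}
For $u=0$ the triangle is equilateral and both statements are equalities.
Let $u>0$, and define the positive decreasing function
\[
 \Theta(\eta)=(1-0.726\eta^2+0.095\eta^3+0.043\eta^4)^2(1-0.59\eta^2).
\]
Substitution gives Table~\ref{tab:values}.

\begin{table}[ht]
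\centering
\caption{Upper bounds for $\Theta$ and lower bounds for $p_G$ and $p_H$.}
\label{tab:values}
\begin{tabular}{ccccccc}
\toprule
$\eta$&$0$&$0.55$&$0.67$&$0.713$&$0.76$&$0.78$\\
\midrule
$\Theta$&$1$&$0.526$&$0.373$&$0.321$&$0.268$&\\
$p_G$&&$0.066$&$0.034$&$0.025$&$0.0177$&$0.0147$\\
$p_H$&&$4.75$&$2.04$&$1.19$&&\\
\bottomrule
\end{tabular}
\end{table}

Between consecutive nodes, compare the polynomial at the right endpoint
with $\Theta$ at the left endpoint. On $[0,0.4]$ use $p_H>4.43$ instead.
This shows that
\[
 p_H>3\Theta\quad\text{on }[0,0.713],\qquad
 p_G>\Theta/20\quad\text{on }[0,0.78].
\]

For the harmonic mean, Lemma~\ref{lem:cap} covers $r\leq1.46$. If
$r\geq1.46$, then $\eta\leq0.713$ by \eqref{eq:eta}. Since $9e^2<390$,
parts~(1) and~(3) of Lemma~\ref{lem:DS} give
\[
 \frac{16\pi^2}{HL^2}\geq1+\frac{\mathcal Y-\mathcal W}{9}
 \geq1+\frac{u\,p_H(\eta)}{390\,\Theta(\eta)}\geq1+\frac u{130}.
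\]

For the product and $\eta\leq0.78$, parts~(1) and~(2) give the lower bound
$1+u\,p_G/\Theta\geq1+u/20$. Suppose $\eta\geq0.78$. The largest squared
side is at least $\frac13\Sigma(1+\eta/2)$ and equals $4$. Hence
$A^2\leq3(1-u)/(1+\eta/2)^2$, and part~(4) gives
\[
 \frac{27\mu_2\mu_3A^2}{16\pi^4}<\frac{7290}{16\pi^4}\cdot
 \frac{1-0.78^2}{1.39^2}<0.949<\frac{20}{21}\leq\frac1{1+u/20}.\qedhere
\]
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the stronger inequality
\begin{equation}\label{eq:gap}
 \kappa=\frac{GA}{\pi\mu_*}\leq1-\frac{\lambda^2}{40}.
\end{equation}
For $\lambda=0$ this is the Szeg\H{o}--Weinberger inequality. For
$\lambda^2\geq1/8$ we have $\lambda>7/20$, and \eqref{eq:BH} gives
\[
 \kappa=\frac{\mu_3A}{\pi\mu_*}\cdot\frac{1-\lambda}{1+\lambda}
 \leq\frac{26}{27}<1-\frac1{40}.
\]
In the remaining range, scale $\Omega$ as in \eqref{eq:scale} and position
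it by Lemma~\ref{lem:position} for the pair \eqref{eq:F}.
Proposition~\ref{prop:geometric} then yields
\[
 -\frac{\lambda^2}{40}\geq\frac1A\int_\Omega w
 \geq(\kappa-1)\,\frac1A\int_\Omega
 \bigl(\alpha_1\omega_1f_1^2+\alpha_2\omega_2f_2^2\bigr).
\]
The last average lies in $[0,1]$, because $\alpha_i\omega_i<1$ and
$|F|\leq1$. Hence $\kappa<1$ and $1-\kappa\geq\lambda^2/40$.

If $\kappa=1$, then \eqref{eq:gap} forces $\mu_2=\mu_3=\pi\mu_*/A$, so
$\Omega$ is a disk by the equality case in \cite{Weinberger}. Conversely,
disks give equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Put $z=\frac12\log(\mu_3/\mu_2)$. The equilateral eigenvalue is double, so
affine comparison gives $z\leq\artanh\eta$. Tang and Zhang proved that
$\mu_3\leq4\mu_2$ on convex domains \cite{TZ}, so also
$z\leq\log2=\artanh(3/5)$. Convexity of $\artanh$ now gives
$z\leq\frac53\eta\log2$, and hence $z^2\leq1.34u$.

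We have $\log(M_p/G)=p^{-1}\log\cosh(pz)$. Its derivative in $p$ is at most
$z^2/2$, since $y\tanh y-\log\cosh y\leq y^2/2$. Thus
\[
 M_{-99/100}\leq He^{1.34u/200},\qquad M_{1/30}^2\leq G^2e^{1.34u/30}.
\]
For $u>0$ these exponentials are strictly smaller than
$e^{u/131}\leq1+u/130$ and $e^{u/21}\leq1+u/20$, respectively.
Proposition~\ref{prop:triangle} proves both inequalities, strictly unless
$T$ is equilateral. The equilateral triangle of side one has
$\mu_2=\mu_3=16\pi^2/9$ and gives equality.

Finally, consider the rhombus formed by two such triangles. Its spectrum is
the union of the Neumann spectrum of one triangle and the spectrum with a
Dirichlet condition on one side. The first mixed eigenfunction reflects to
the Dirichlet ground state of the regular hexagon of area $3\sqrt3/2$. By
the Faber--Krahn inequality, its eigenvalue exceeds $6.99$. The second
mixed eigenvalue is at least the second Neumann eigenvalue $16\pi^2/9$.
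Therefore
\[
 \frac1{\mu_2}+\frac1{\mu_3}\leq\frac1{6.99}+\frac9{16\pi^2}
 <0.201<\frac2{\pi^2}.
\]
Since $L=4$, this says that $HL^2>16\pi^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stability}]
The triangle estimates follow from Proposition~\ref{prop:triangle} and
$2\mathcal A\leq u<1$. For a general domain, put $\delta=1-\kappa$. The bound
$\delta\geq\lambda^2/40$ is \eqref{eq:gap}. By \cite[Theorem~1.5]{LW}, an
absolute positive multiple of $\mathcal F^2$ is bounded above by
\[
 \frac\pi A\left(\frac1{\mu_2}+\frac1{\mu_3}\right)-\frac2{\mu_*}
 =\frac2{\mu_*}\left(\frac{1+\lambda^2}{(1-\lambda^2)(1-\delta)}-1\right).
\]
If $\delta\leq1/80$, then $\lambda^2\leq40\delta\leq1/2$, and the right side
is at most an absolute multiple of $\delta$. If $\delta>1/80$, use
$\mathcal F\leq2$.
\end{proof}

\appendix
\section{Scalar integrals and rational bounds}\label{app:integrals}

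\noindent\emph{Radial moments.}
Write $\mu=\mu_*$, and set
\[
 I_j=\int_0^1\rho^{j+1}g^2\dd\rho,\qquad K_j=\int_0^1\rho^{j+1}g'^2\dd\rho.
\]
The profile satisfies $\rho(\rho g')'=(1-\mu\rho^2)g$, with
$g(0)=g'(1)=0$ and $g(1)=1$. For $j\geq0$ we have
$2\int_0^1\rho^jgg'\dd\rho=1-jI_{j-2}$. Multiply the equation by
$2\rho^jg'$ and by $\rho^{j-1}g$, and integrate by parts:
\begin{align*}
 -jK_j&=1-\mu-jI_{j-2}+\mu(j+2)I_j,\\
 K_j&=\mu I_j+(j^2/2-1)I_{j-2}-j/2.
\end{align*}
Eliminating $K_j$ for $j=0,2,4$ gives
\[
 I_0=\frac{\mu-1}{2\mu},\qquad I_2=\frac{\mu+1}{6\mu},\qquad
 I_4=\frac{(\mu+4)(\mu-1)}{10\mu^2}.
\]
The same identities give
\[
 \int_0^1\rho\,g_+^2\dd\rho=\mu I_0+1,\qquad
 \int_0^1\rho^5g_+^2\dd\rho=\mu I_4+4I_2-1.
\]
Division by $I_0$ proves \eqref{eq:moments}.

\smallskip\noindent\emph{The coefficients in \eqref{eq:cubic}.}
The tabulated value of $\sqrt{\mu_*}$ \cite[Table~9.5]{AS} gives
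$3.3899<\mu<3.39$. Hence $0.6122<m_2<0.6123$, $\mu m_4>1.477$, and
$n_4<1.091$. It follows that
\begin{align*}
 c_0&<28.41-0.6122\cdot49.677<-2,\\
 c_1&<0.6123\cdot17.273-5.559+1.85-1.477<5.4,\\
 c_2&<0.6123\cdot5.78-4-1.477<-1.9.
\end{align*}

\smallskip\noindent\emph{Integrals on the right isosceles triangle.}
With $h=1-\zeta$, integration over $-h<\xi<h$ gives
\begin{align*}
 \int(\partial_\zeta v_1)^2\dd\xi
 &=\frac{\pi^2}2(1+\cos\pi h)\Bigl(h-\frac{\sin\pi h}\pi\Bigr),&
 \int(\partial_\zeta v_2)^2\dd\xi&=2\pi^2h\sin^2\pi h,\\
 \int e_1^2\dd\xi&=\frac12(1+\cos\pi h)\Bigl(h+\frac{\sin\pi h}\pi\Bigr),&
 \int e_2^2\dd\xi&=2h+h\cos2\pi h-\frac{3\sin2\pi h}{2\pi}.
\end{align*}
The expressions in the first row have integrals $\pi^2/4-2$ and $\pi^2/2$
over $0<h<1$. Together with
$\int_D((\partial_\xi v_i)^2+(\partial_\zeta v_i)^2)=\nu_i$, this proves
\eqref{eq:Zmass}. Multiplying the second row by $\pi^2h(1-h)/2$ and
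integrating gives $k_1$ and $k_2$.

\end{document}
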